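\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sW}{\mathcal{W}}
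\newcommand{\rig}{\mathrm{rig}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Mat}{Mat}

\title[Subadditivity of Kodaira dimension over an arbitrary base]{On subadditivity of Kodaira dimension in positive characteristic over an arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Iitaka's inequality for separable fibrations of smooth projective varieties in positive characteristic, over any base and in any dimension, when the geometric generic fiber has a smooth projective model whose middle crystalline cohomology has a slope smaller than one. The proof uses no minimal models, abundance or resolution of singularities.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Iitaka's conjecture $C_{n,m}$ predicts that a fiber space $f : X \to Y$ and its geometric generic fiber $F$ satisfy
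\begin{equation}
\label{eq:Iitaka}
\kappa(X) \geq \kappa(F) + \kappa(Y).
\end{equation}
In positive characteristic, Patakfalvi \cite[Theorem 1.1]{Pat} established this for separable $f$ under two hypotheses: $Y$ is of general type, and the Hasse--Witt matrix of $F$ is not nilpotent. In this article we remove the hypothesis on $Y$. Our hypothesis on $F$ is phrased in terms of Witt vector cohomology, and it allows the Hasse--Witt matrix to be nilpotent.

\begin{theorem}
\label{thm:main}
Let $X$ and $Y$ be smooth projective varieties over an algebraically closed field of characteristic $p>0$, and let $f : X \to Y$ be a separable surjection with $f_* \sO_X = \sO_Y$. Suppose that the geometric generic fiber $F$, of dimension $n$, is birational to a smooth projective variety $\widetilde F$ with $H^n(\widetilde F, W\sO_{\widetilde F}) \otimes \bQ \neq 0$. Then
\begin{equation}
\label{eq:main}
\kappa(X) \geq \kappa(K_F) + \kappa(Y).
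\end{equation}
In particular, \eqref{eq:Iitaka} holds.
\end{theorem}

\begin{remark}
The fiber $F$ is integral and Gorenstein, but it may be very singular. We write $\kappa(K_F)$ for the Iitaka dimension of its dualizing sheaf. It is at least the birational invariant $\kappa(F) = \kappa(\widetilde F)$ by \cite[Appendix B]{Pat}, so \eqref{eq:main} implies \eqref{eq:Iitaka}.
\end{remark}

\begin{remark}
\label{rem:hypothesis}
For smooth $F$, the space $H^n(F, W\sO_F) \otimes \bQ$ is the part of slope less than one in the crystalline cohomology of degree $n$. Its non-vanishing is thus the $p$-adic counterpart of the condition $p_g(F)>0$. If $H^n(F, W\sO_F)$ has no torsion, our hypothesis is equivalent to $p_g(F)>0$, whereas the Hasse--Witt condition asks in addition that the slope zero occurs. Torsion can make the Hasse--Witt matrix non-nilpotent while our hypothesis fails, as happens for some Enriques surfaces in characteristic two. Theorem \ref{thm:effective} below applies under either condition.
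\end{remark}

\begin{remark}
Newton polygons rise under specialization, so it suffices to check the hypothesis on one fiber over a point above which $f$ is smooth. It holds for all curves of positive genus, for all surfaces whose $H^2$ is not purely of slope one, and for Calabi--Yau varieties of finite height. Over $\bF_q$ it says that some Frobenius eigenvalue on the middle cohomology is not divisible by $q$.
\end{remark}

\begin{remark}
\emph{Earlier results.} In characteristic zero, \eqref{eq:Iitaka} is due to Kawamata and Viehweg for bases of general type \cite{Kaw,Vie}, and to Koll\'ar for fibers of general type \cite{Kol}. Proofs of the full conjecture in characteristic zero have recently appeared in the preprints \cite{OAI,FX}.

In characteristic $p$, inequality \eqref{eq:main} is false without some hypothesis on $F$ \cite{CEKZ}. Subadditivity is known in relative dimension one \cite{CZ} and in many cases for threefolds \cite{BCZ,EZ,Zha}. In arbitrary dimension, Ejiri \cite{Eji1,Eji2} proved it for certain bases that are curves or of general type, when the canonical ring of the fiber is finitely generated and has a large Frobenius stable part. Patakfalvi \cite{Pat2} showed that $K_{X/Y}$ is pseudo-effective if $F$ is not uniruled, and deduced \eqref{eq:main} when moreover $K_F$ and $K_Y$ are big. Baudin \cite[Theorem E]{Bau} treated fibrations over abelian varieties under a Hasse--Witt hypothesis. Theorem \ref{thm:main} puts no restriction on the base or on the dimensions, and it does not ask $K_F$ to be big or abundant, or to have a finitely generated section ring.
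\end{remark}

The smooth model $\widetilde F$ is not really needed. For a projective variety $F$ of dimension $n$, choose an alteration $F' \to F$ with $F'$ smooth and projective \cite{dJ}. We call the dimension of the image of
\[
H^n(F, W\sO_F) \otimes \bQ \to H^n(F', W\sO_{F'}) \otimes \bQ
\]
the \emph{Witt genus} $g_W(F)$. By Lemma \ref{lem:genus}, it does not depend on $F'$ and it is positive in the situation of Theorem \ref{thm:main}. Hence Theorem \ref{thm:main} is a special case of the next statement. From now on a \emph{fibration} is a separable surjection $f : X \to Y$ of projective varieties with $f_* \sO_X = \sO_Y$, where $X$ is normal and Gorenstein and $Y$ is smooth.

\begin{theorem}
\label{thm:general}
Let $f : X \to Y$ be a fibration whose geometric generic fiber satisfies $g_W(F)>0$. Then for every effective $\bQ$-Cartier $\bQ$-divisor $\Delta$ on $X$,
\[
\kappa(K_X + \Delta) \geq \kappa(K_F + \Delta_F) + \kappa(Y).
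\]
\end{theorem}

No condition is imposed on the singularities of $(X,\Delta)$ or $(F, \Delta_F)$. The first step of the proof works under a weaker hypothesis, and it already contains \cite[Theorem 1.1]{Pat}.

\begin{theorem}
\label{thm:effective}
Let $f : X \to Y$ be a fibration of relative dimension $n$. Suppose that the Hasse--Witt matrix of $F$ is not nilpotent, or that $H^n(F, W\sO_F) \otimes \bQ \neq 0$. Then $\kappa(K_{X/Y}) \geq 0$. Consequently $\kappa(K_X) \geq \kappa(Y)$, and if $Y$ is of general type then $\kappa(K_X) \geq \kappa(K_F) + \kappa(Y)$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:general} becomes false if $g_W(F)>0$ is replaced by the Hasse--Witt condition, even for $\Delta = 0$; see Section \ref{sec:example}. On the other hand, we do not prove the whole conjecture. For smooth fibers with $g_W(F) = 0$, which include those with $p_g(F)=0$, we obtain nothing beyond Theorem \ref{thm:effective}.
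\end{remark}

Over a base of general type it is enough to find sections of multiples of $K_{X/Y}$ after adding a small ample divisor from $Y$, as is done in \cite{Pat}. Over an arbitrary base nothing may be added. The required sections are provided by the following theorem.

\begin{theorem}
\label{thm:functions}
Let $f : X \to Y$ be a fibration with $g_W(F)>0$. There are $r>0$ and $D_0 \in |rK_{X/Y}|$ such that for every Cartier divisor $D \geq D_0$, the ring $\sO(F \setminus D_F)$ is spanned over $\overline{k(Y)}$ by elements that are integral over $\sO(X \setminus D)$.
\end{theorem}

The proof starts from the linear functionals on $H^n(F, W\sO_F)$ that are eigenvectors of Frobenius for the smallest relevant slope. They take integral values on every model of $F$. Reducing one of them modulo $p$ gives a canonical form on $F$, whose norm defines $D_0$.

Next, given a function $x$ on $F \setminus D_F$, we use these functionals to build a non-linear map $\Theta : E^s \to E$, where $E = H^0(F, \sO(mD))$. This map is homogeneous of degree less than one, and it preserves integrality at each divisor of $Y$. Consider a system of equations that expresses unknown elements of $E$ as linear combinations, with coefficients in $k$, of values of $\Theta$ at these same elements. By the two properties of $\Theta$, its solutions have no poles on $Y$.

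We find enough solutions provided $x$ is a value of $\Theta$ at arguments in the span of $1$ and $x$. Arranging this is the hardest step. It is here that we use the Witt genus, through a weight argument over finite fields.

\subsection{Organization}

Section \ref{sec:Witt} introduces the functionals. Section \ref{sec:families} proves their integrality and constructs $D_0$. Section \ref{sec:Dirac} proves the relation that will exhibit $x$ as a value of $\Theta$. Section \ref{sec:lemmas} contains two lemmas: one turns functionals into functions, and the other solves the equations above. The theorems are proved in Section \ref{sec:argument}, and Section \ref{sec:example} gives the example. The appendices supply two statements on Frobenius eigenvalues used in Section \ref{sec:Dirac}.

\subsection{Notation}

The base field $k$ is algebraically closed of characteristic $p>0$. For a fibration $f : X \to Y$ we put $K = k(Y)$, $\Omega = \overline K$, $F = X_\Omega$ and $n = \dim F$. We assume $n>0$ and $\dim Y>0$, since the theorems are immediate otherwise. We write $\sA$ for the set of valuation rings of $\Omega$ that extend the local ring of a codimension one point of $Y$. They have rank one and contain $k$.

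The Frobenius, the Verschiebung and the Teichm\"uller lift of Witt vectors are $\varphi$, $V$ and $[\,\cdot\,]$. On $W(B)$, for a perfect ring $B$, we write $\sigma$ in place of $\varphi$. We put $\bT(B) = W(B)[1/p]/W(B)$ and identify its $p$-torsion with $B$. For a line bundle $L$ on a scheme $Z$, the invertible $W\sO_Z$-module $WL$ has local sections $(a_0,a_1,\dots)$ with $a_i \in L^{p^i}$. There are maps $\varphi : WL \to WL^p$ and $V : WL^p \to WL$. An Iitaka dimension of an effective Cartier divisor will always be computed as the transcendence degree of the ring of regular functions on its complement.

\section{Witt vector cohomology}
\label{sec:Witt}

Let $Z$ be a projective scheme over a perfect ring $B$, and suppose that $Z$ is covered by $n+1$ affine open sets. This holds if $Z$ is a base change of a projective scheme with fibers of dimension at most $n$ over a local ring with infinite residue field, which will always be the case. We write
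\[
H(Z,L) = H^n(Z, WL), \qquad H(Z) = H(Z, \sO_Z), \qquad H(Z,L)/V^j = H(Z,L)/V^j H(Z, L^{p^j}).
\]
The group $H(Z,L)$ is the cokernel of the last differential of a \v{C}ech complex. We use the following standard facts.

\begin{enumerate}
\item[(W1)] We have $H(Z,L)/V^j = H^n(Z, W_jL)$. If $B$ is a field, these $W(B)$-modules have finite length and their inverse limit is $H(Z,L)$.
\item[(W2)] If $B \to B'$ is a flat map of perfect rings, then $H(Z_{B'},L)/V^j = (H(Z,L)/V^j) \otimes_{W(B)} W(B')$. Indeed, $W_j(B')$ is flat over $W_j(B)$, and for a $B$-algebra $R$ the map $W_j(R) \otimes_{W_j(B)} W_j(B') \to W_j(R \otimes_B B')$ is bijective on the graded pieces of the $V$-filtration.
\item[(W3)] If $B$ is a field, $H(Z)$ is finitely generated over the Noetherian ring $W(B)_\sigma[[V]]$. Its torsion is killed by a power of $p$, and its quotient by the torsion is finitely generated over $W(B)$. For each $i$, the isocrystal $H^i(Z,W\sO_Z)_\bQ$ is functorially the part of slope less than one of the rigid cohomology $H^i_\rig(Z)$. See \cite[III, \S 2]{Blo} and \cite[Theorem 1.1 and \S 2]{BBE}.
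\end{enumerate}

\begin{lemma}
\label{lem:genus}
The Witt genus of a projective variety $F$ of dimension $n$ over an algebraically closed field does not depend on the alteration. If $F$ is birational to a smooth projective $\widetilde F$ with $H(\widetilde F)_\bQ \neq 0$, then $g_W(F)>0$.
\end{lemma}

\begin{proof}
Pullback along an alteration between smooth projective varieties is injective on rational crystalline cohomology. Any two alterations are dominated by a third, so the first claim follows from (W3).

Let $G$ be the graph of $F \dashrightarrow \widetilde F$. For the birational morphism $G \to F$, the $i$-th direct image of $\sO_G$ has support of dimension less than $n-i$ if $i>0$, and it agrees generically with $\sO_F$ if $i=0$. Hence $H^n(F,\sO_F) \to H^n(G,\sO_G)$ is surjective. By (W1) and successive approximation, so is $H(F) \to H(G)$. Take for $F'$ an alteration of $G$. The image of $H(F)_\bQ$ in $H(F')_\bQ$ then contains the image of $H(\widetilde F)_\bQ$, which is not zero.
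\end{proof}

\begin{notation}
\label{not:slope}
Let $F$ be a projective variety of dimension $n$ over an algebraically closed field $\Omega$. Let $F' \to F$ be a projective alteration such that the image $\bH$ of $H(F)_\bQ \to H(F')_\bQ$ is not zero. We do not yet require $F'$ to be smooth, so $F'=F$ is allowed. Write the smallest slope of $\bH$ as $a/b$, with integers $0 \leq a < b$ and $b \geq 2$. Let $\bD$ be the summand of $\bH$ of this slope, and let $\pi : H(F) \to \bD$ be the projection.

Let $\Lambda$ be the $\bQ_p$-vector space of $W(\Omega)$-linear maps $\lambda : H(F) \to W(\Omega)[1/p]$ that factor through $\pi$ and satisfy
\begin{equation}
\label{eq:eigen}
\lambda \varphi^b = p^a \sigma^b \lambda, \qquad \text{or equivalently} \qquad \lambda V^b = p^{b-a} \sigma^{-b} \lambda.
\end{equation}
\end{notation}

By the Dieudonn\'e--Manin theorem, $\Lambda$ spans the dual of $\bD$. Each $\lambda \in \Lambda$ has bounded image by (W3), so $\lambda(V^j H(F))$ tends to zero as $j$ grows.

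\begin{lemma}
\label{lem:lambda0}
There is $\lambda_0 \in \Lambda$ with $\lambda_0(H(F)) \not\subseteq W(\Omega)$ and $\lambda_0(VH(F)) \subseteq W(\Omega)$.
\end{lemma}

\begin{proof}
Divide a non-zero $\lambda \in \Lambda$ by a power of $p$ so that its image is not contained in $W(\Omega)$. Let $j$ be maximal with $\lambda(V^jH(F)) \not\subseteq W(\Omega)$, and put $\lambda_0 = \sigma^j \lambda V^j$.
\end{proof}

We fix such a $\lambda_0$. Its composite with the projection to $\bT(\Omega)$ is a non-zero linear form on $H(F)/V = H^n(F,\sO_F)$. We denote the corresponding section of the dualizing sheaf by $\omega_0 \in H^0(F,\omega_F)$.

\section{Behavior of the functionals in families}
\label{sec:families}

A \emph{model} of $F$ will mean a flat projective scheme $\sF$ with generic fiber $F$ over a rank one valuation ring $A$ of $\Omega$. Such a ring is perfect, and $W(A)[1/p] \cap W(\Omega) = W(A)$. The $A$-module $H^n(\sF,\sO_\sF)$ is finitely generated.

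The next proposition extends to positive slopes the classical fact that forms fixed by the Cartier operator satisfy integral equations.

\begin{proposition}
\label{prop:integral}
In the situation of Notation \ref{not:slope}, let $\sF$ be a model of $F$ over $A$. Then every $\lambda \in \Lambda$ maps $H(\sF)$ into $W(A)[1/p]$. In particular, the linear form $\omega_0$ maps $H^n(\sF,\sO_\sF)$ into $A$.
\end{proposition}

\begin{proof}
Let $\sF'$ be the closure of $F'$ in a projective space over $\sF$. Put $M_A = H(\sF')$ and $M = H(F')$.

\emph{We claim that there is $0 \neq t \in A$ such that $[t]$ kills the kernel of $M_A/V^j \to M/V^j$ for all $j$.} This kernel consists of the elements killed by some non-zero Teichm\"uller lift. The operator $V^i$ induces a semilinear surjection from $P = H^n(\sF',\sO_{\sF'})$ onto $V^iM_A/V^{i+1}M_A$. The kernels $I_i$ of these surjections increase with $i$, so their saturations in $P$ stabilize. Each saturation is finitely generated, because the quotient of $P$ by it is free. Hence a single $t_0 \neq 0$ kills the torsion of every $P/I_i$. Thus $[t_0^{1/p^i}]$ kills the torsion of $V^iM_A/V^{i+1}M_A$. Since $\sum_i p^{-i} \leq 2$, we can take $t = t_0^2$.

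Isocrystals over $\Omega$ are semisimple, so $\lambda$ factors through a functional on $M$ that satisfies \eqref{eq:eigen}. We denote it by $\lambda$ as well, and scale it so that $\lambda(M) \subseteq W(\Omega)$. Let $c \in M_A$ come from $H(\sF)$. Its image in $M_\bQ$ lies in $\bH$, where all slopes are at least $a/b$. Therefore the elements
\[
V^{-aj} \varphi^{(b-a)j} c = p^{-aj} \varphi^{bj} c \qquad (j \geq 0)
\]
form a bounded subset of $M_\bQ$. The torsion of $M$ is bounded, so there is an $N$ with $p^N \varphi^{(b-a)j} c \in V^{aj} M$ for all $j$. By the claim,
\[
[t]\, p^N \varphi^{(b-a)j} c = V^{aj} c_j \quad \text{for some } c_j \in M_A.
\]
Apply $\lambda \varphi^{aj}$ and divide by $p^{aj}$. This gives
\begin{equation}
\label{eq:integral}
[t^{p^{aj}}]\, \sigma^{bj}\big(p^N \lambda(c)\big) = \lambda(c_j).
\end{equation}

Fix $r>0$. Modulo $p^r$, the map $\lambda$ on $M_A$ factors through the finitely generated $W(A)$-module $M_A/V^{br}$. So there is $0 \neq t' \in A$, independent of $j$, such that the image of $[t']\lambda(c_j)$ in $W_r(\Omega)$ lies in $W_r(A)$. By \eqref{eq:integral}, the same holds for $[\epsilon_j]\, p^N \lambda(c)$, where $\epsilon_j = (t' t^{p^{aj}})^{1/p^{bj}}$. The valuation of $\epsilon_j$ tends to zero because $a<b$. As $A$ has rank one, the first $r$ Witt components of $p^N\lambda(c)$ lie in $A$. This holds for all $r$, so $p^N \lambda(c) \in W(A)$.
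\end{proof}

We use relative duality in the following form. If $Z$ is flat and projective of relative dimension $n$ over a discrete valuation ring $A_0$, and $B$ is a flat $A_0$-algebra, then
\begin{equation}
\label{eq:duality}
\Hom_B\big(H^n(Z_B, L^{-1}), B\big) = H^0(Z, \omega_{Z/A_0} \otimes L) \otimes_{A_0} B
\end{equation}
for every line bundle $L$ on $Z$.

\begin{proposition}
\label{prop:divisor}
Let $f : X \to Y$ be a fibration. Let $0 \neq \omega_0 \in H^0(F,\omega_F)$ be any form that maps $H^n(\sF,\sO_\sF)$ into $A$ for all models $\sF/A$ of $F$. Then there are $r>0$ and a non-zero $\nu \in H^0(X, \omega_{X/Y}^r)$ with the following properties.
\begin{enumerate}
\item The divisor $D_0$ of $\nu$ contains each prime divisor of $X$ whose image in $Y$ has codimension at least two.
\item For $A \in \sA$, the form $\omega_0$ is a regular section of $\omega_{X_A/A}$, and it divides $\nu$ on $X_A$.
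\end{enumerate}
\end{proposition}

\begin{proof}
The form $\omega_0$ is defined over a finite extension $K'$ of $K$, say of degree $r$. Let $\nu \in H^0(X_K, \omega_{X/Y}^r)$ be its norm. It is not zero, because $X_{K'}$ is integral.

By flattening \cite{RG}, there is a projective birational morphism $Y_1 \to Y$, with $Y_1$ normal, such that the main component $X_1$ of $X \times_Y Y_1$ is flat over $Y_1$. Let $\gamma$ be the generic point of a prime divisor of $X$ that does not dominate $Y$. The morphism $X_1 \to X$ is an isomorphism over $\gamma$. By flatness, $\gamma$ maps to a codimension one point $y \in Y_1$. Put $A_0 = \sO_{Y_1,y}$, and let $A_0'$ be its integral closure in $K'$. It is finite and free over $A_0$.

By the hypothesis and \eqref{eq:duality}, the form $\omega_0$ lies in $H^0((X_1)_{A_0}, \omega_{X_1/Y_1}) \otimes_{A_0} A$ for each extension $A$ of $A_0$ to $\Omega$. So it lies in $H^0((X_1)_{A_0}, \omega_{X_1/Y_1}) \otimes_{A_0} A_0'$. Its norm $\nu$ is therefore regular at $\gamma$ as a section of
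\[
\omega_{X_1/Y_1}^r = \omega_{X/Y}^r\big(-r K_{Y_1/Y}|_{X_1}\big).
\]
Since $Y$ is smooth, $K_{Y_1/Y}$ is effective and contains every exceptional divisor. Hence $\nu$ is a regular section of $\omega^r_{X/Y}$, and (1) holds.

If $y$ is a codimension one point of $Y$ itself, then $(X_1)_{A_0} = X_{A_0}$. In this case (2) follows from the above, because a section divides its norm by the Cayley--Hamilton theorem.
\end{proof}

\section{Dirac classes}
\label{sec:Dirac}

In this section we are in the situation of Notation \ref{not:slope}, and \emph{$F'$ is smooth}. We fix a line bundle $L$ on $F$ with two linearly independent sections $s$ and $s'$. Our aim is the following relation.

\begin{proposition}
\label{prop:relation}
The map $H(F,L^{-1}) \to \bT(\Omega)$ given by $c \mapsto \lambda_0([s]c)$ is a finite sum of maps of the form
\[
c \mapsto \lambda\big( V^e[\beta s^i s'^{\,p^e-i}] \cdot c \big), \qquad \lambda \in \Lambda,\quad \beta \in \Omega, \quad 0 \leq i < p^e.
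\]
\end{proposition}

The content lies in the strict inequality $i<p^e$. If the relation failed, there would be a cohomology class that behaves like a measure concentrated on one member of the pencil spanned by $s$ and $s'$. We now define such classes. Let $P_l \subseteq W(\Omega[S,T])$ be the module of Witt vectors whose $i$-th component is a form of degree $lp^i$ for all $i$.

\begin{definition}
Let $Z$ be a projective scheme of dimension $n$ over $\Omega$, with a line bundle $L$ and sections $s,v$ of $L$. Let $\pi_Z : H(Z) \to \bD$ be a $W(\Omega)$-linear map that commutes with $\varphi$, and hence with $V$. An element $c \in H(Z,L^{-l})$ is a \emph{Dirac class} of weight $l$ and mass $d \in \bD$ if
\[
\pi_Z\big(w(s,v)\, c\big) = w(1,0)\, d \qquad \text{for all } w \in P_l.
\]
\end{definition}

Necessarily $d = \pi_Z([s]^l c)$. Since $V$ is topologically nilpotent on $\bD$, it suffices to test the condition on the elements $V^e[\beta S^iT^j]$ of $P_l$. In particular, the condition is preserved when $\Omega$ is enlarged. If $c$ is a Dirac class of weight $l$ and mass $d$, then:
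\begin{enumerate}
\item[(D1)] $\varphi c$ is a Dirac class of weight $pl$ and mass $\varphi d$.
\item[(D2)] For a form $G$ of degree $l' \leq l$, the class $[G(s,v)]c$ is a Dirac class of weight $l-l'$ and mass $[G(1,0)]d$.
\end{enumerate}
The second rule is clear. The first follows from $V(w\, \varphi c) = (Vw)c$ and the injectivity of $V$ on $\bD$.

\begin{proposition}
\label{prop:Dirac}
Every Dirac class of weight one for $(F,L,s,s',\pi)$ has mass zero.
\end{proposition}

\begin{proof}
Suppose there is one of non-zero mass. We show that a Frobenius eigenvalue of $F'$ then appears in every member of a family of Kummer twists, contrary to Lemma \ref{lem:Kummer}. Fix an odd prime $\ell \neq p$.

\smallskip
\emph{Step 1: we remove the local monodromy.} Let $F^\circ = \{s \neq 0\}$ and $u_0 = s'/s : F^\circ \to \bA^1$. The fibers of $u_0$ have dimension less than $n$. Choose a finite separable extension $\Omega((T))$ of $\Omega((u_0))$ over which the local monodromy at $0$ of all the sheaves $R^j (u_0)_! \bF_\ell$ becomes trivial. Then $u_0$ is a power series in $T$ with non-zero derivative. By Hensel's lemma, any sufficiently close power series is obtained from it by a change of uniformizer. So we may assume $u_0 = R(T)$, where $R$ is a monic polynomial. Let $\delta$ be its degree, and write $R = T^m Q$ with $m \geq 1$ and $Q(0) \neq 0$. Let $R^h(S,T)$ and $Q^h(S,T)$ be the homogenizations.

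In the total space of $L$, with tautological section $v$, let $Z$ be defined by
\[
R^h(s,v) = s^{\delta-1} s'.
\]
It is finite and flat over $F$. Put $Z^\circ = \{s \neq 0\}$ and $u = v/s : Z^\circ \to \bA^1$. The map $u$ is the base change of $u_0$ along $R$. Hence on a punctured neighborhood of $0$, each $R^j u_! \bF_\ell$ agrees with a sheaf that is lisse at $0$.

There is a $W\sO_F$-linear trace $\Tr : W\sO_Z \to W\sO_F$ that commutes with $\varphi$. It is the sum over the $\delta$ roots $v$ of the equation, computed in a splitting algebra. The components of this sum are symmetric in the roots, so they lie in $\sO_F$. For $w \in P_l$, this description gives $\Tr(w(s,v)) = \widetilde w(s,s')$, where $\widetilde w \in P_l$ and
\[
\widetilde w(1,0) = \sum_{R(t)=0} w(1,t),
\]
the roots being counted with multiplicity. Put $\pi_Z = \pi \circ \Tr$.

By (D1) and (D2), there is a Dirac class $c_1$ on $F$ of weight $\deg Q+1$ and mass $d_1 \neq 0$. For $w \in P_1$ we get
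\[
\pi_Z\big(w(s,v) [Q^h(s,v)]\, c_1\big) = \sum_{R(t)=0} w(1,t)[Q(t)]\, d_1 = w(1,0) \cdot m[Q(0)]\, d_1.
\]
So $(Z,L,s,v,\pi_Z)$ has a Dirac class of weight one and non-zero mass.

Choose a smooth connected $\bF_{p^b}$-variety $U_0$, with function field $K_0 \subseteq \Omega$, over which the schemes, sections and sheaves above spread out. We arrange that at each closed point of $U_0$ the variety $F'$ remains smooth, the fibers of $u$ have dimension less than $n$, and the inertia group at $0$ acts trivially on the generic stalks of all $R^ju_!\bF_\ell$. That group then acts unipotently on the generic stalks of $R^ju_!\bQ_\ell$. Indeed, its eigenvalues are roots of unity by Grothendieck's monodromy theorem, and they are congruent to $1$ modulo $\ell$.

\smallskip
\emph{Step 2: Kummer covers.} Let $z$ be an indeterminate, and replace $\Omega$ by an algebraic closure of $\Omega(z)$. The group $\Gamma = \Aut(\Omega/K_0(z))$ acts semilinearly on all the cohomology groups below, and $\pi_Z$ is equivariant. Put
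\[
N = p^b-1, \qquad G = S^{N-1}(S - T/z),
\]
and let $\widetilde Z \to Z$ be the cover $y^N = G(s,v)$ in the total space of $L$.

The action of $\mu_N = \bF_{p^b}^\times$ on $y$ decomposes $W\sO_{\widetilde Z}$ into eigensheaves, each stable under $\varphi^b$. The invariant one is $W\sO_Z$. Let $\sW$ be the one on which $\zeta \in \mu_N$ acts as $[\zeta]$. It consists of the vectors $(a_i)$ such that $\zeta$ acts on $a_i$ as $\zeta^{p^i}$. The section $G(s,v)$ is not a zero divisor, so we have an exact sequence
\begin{equation}
\label{eq:Kummer}
0 \to WL^{-1} \xrightarrow{\ [y]\ } \sW \to \sQ \to 0.
\end{equation}
The sheaf $\sQ$ is supported on $\{G(s,v)=0\}$, which has dimension less than $n$. The operator $\varphi^b$ on $\sW$ restricts to $\Phi = [G(s,v)]\varphi^b$ on $WL^{-1}$.

Let $j$ be a multiple of $b$. A local section of $\sW$ can be written as $\sum_{i<j} V^i[a_i] + V^j a'$ with $a' \in \sW$. Its image under $\varphi^j$ is
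\[
\sum_{i<j} p^i [a_i^{p^{j-i}}] + p^j a',
\]
and each $a_i^{p^{j-i}}$ lies in $yL^{-1}$. Hence $\varphi^j \sQ \subseteq p^j \sQ$. The functor $H^{n-1}$ is right exact on sheaves supported in dimension less than $n$, so
\begin{equation}
\label{eq:slope_one}
\varphi^j H^{n-1}(\sQ) \subseteq p^j H^{n-1}(\sQ).
\end{equation}

\smallskip
\emph{Step 3: a common constituent.} Let $C \subseteq H(Z,L^{-1})$ be the module of Dirac classes of weight one. It is stable under $\Gamma$. By (D1) and (D2) it is also stable under $\Phi$, and the mass map $C \to \bD$ intertwines $\Phi$ with $\varphi^b$.

Suppose that $c \in C$, of mass $d$, maps to zero in $H^n(\sW)$. Then $c$ comes from $H^{n-1}(\sQ)$ by \eqref{eq:Kummer}. So $\Phi^j c \in p^{bj} H(Z,L^{-1})$ for all $j$, by \eqref{eq:slope_one}. As $\pi_Z$ has bounded image, the sequence $p^{-bj}\varphi^{bj} d$ is bounded. The slope of $\bD$ is less than one, so $d=0$.

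It follows that the mass defines a non-zero map to $\bD$ from the span of the image of $C$ in $H^n(\sW)_\bQ$. This map commutes with $\varphi^b$ and $\Gamma$. Now apply the functor
\[
\bV(M) = \{ x \in M : \varphi^b x = p^a x \}.
\]
By Dieudonn\'e--Manin, it is exact on $\varphi^b$-isocrystals over $\Omega$, and it is non-zero on each non-zero subobject of $\bD$. Its values here are finite dimensional representations of $\Gamma$ over $W(\bF_{p^b})[1/p]$. We obtain an irreducible representation $\tau$ that is a constituent of both $\bV(H^n(\sW)_\bQ)$ and $\bV(\bD)$. By (W3), $\tau$ occurs in $\bV(H^n_\rig(F'))$, and its multiplicity in $\bV(H^n_\rig(\widetilde Z))$ exceeds its multiplicity in $\bV(H^n_\rig(Z))$.

\smallskip
\emph{Step 4: specialization.} Apply Lemma \ref{lem:specialization} to $F'$, $Z$ and $\widetilde Z$. Note that $\bV(H^n_\rig(Z))$ is a summand of $\bV(H^n_\rig(\widetilde Z))$. We get a dense open set $U \subseteq U_0 \times (\bA^1_z \setminus 0)$ with the following property. For each closed point $t \in U$, some Frobenius eigenvalue $\alpha_t$ of slope $a/b$ on $H^n_\rig(F'_t)$ has larger multiplicity in $H^n_\rig(\widetilde Z_t)$ than in $H^n_\rig(Z_t)$.

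Since $F'_t$ is smooth and projective, $\alpha_t$ is an algebraic integer of weight $n$ \cite{KM}. It does not occur in $H^i_\rig(\widetilde Z_t)$ or $H^i_\rig(Z_t)$ for $i<n$, where the weights are at most $i$ (see Appendix \ref{app:specialization}). It does not occur for $i>n$ either, since there the slopes are at least one by (W3). So $\alpha_t$ is a reciprocal zero or pole of
\[
\frac{\zeta(\widetilde Z_t)}{\zeta(Z_t)} = \prod_{\chi \neq 1} L\big(Z^\circ_t, \sL_\chi(1-u/z)\big).
\]
Here $\chi$ runs over the non-trivial characters of $\mu_N$, and $\sL_\chi$ is the Kummer sheaf extended by zero. The equality holds because the cover is bijective on rational points over $\{G(s,v)=0\}$.

Fix a closed point $t_0 \in U_0$ in the image of $U$, with residue field $\bF_q$. Let $\Sigma$ be the set of Frobenius eigenvalues on $H^n_\rig(F'_{t_0})$ that are not divisible by $q$. For every closed point $t$ of the fiber $U_{t_0}$ we have $\alpha_t = \alpha^{\deg t}$ for some $\alpha \in \Sigma$. This contradicts Lemma \ref{lem:Kummer}.
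\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:relation}]
Put $M = H(F,L^{-1})$ and $M^\vee = \varinjlim_j \Hom_{W(\Omega)}(M/V^j, \bT(\Omega))$. By (W1) and duality for modules of finite length, $\Hom(M^\vee, \bT(\Omega)) = M$. The finite sums in the statement form a subgroup of the torsion module $M^\vee$. This subgroup is stable under Teichm\"uller scalars, so it is a submodule.

Suppose that it does not contain $\lambda_0([s]\,\cdot\,)$. Since $\bT(\Omega)$ is an injective cogenerator, some $c \in M$ is killed by the submodule and has $\lambda_0([s]c) \neq 0$. The space $\Lambda$ is stable under division by $p$ and spans the dual of $\bD$, so
\[
\pi\big(V^e[\beta s^i s'^{\,p^e-i}] \cdot c\big) = 0 \qquad \text{whenever } i<p^e.
\]
For $i=p^e$ we have $V^e[\beta s^{p^e}] = V^e[\beta] \cdot [s]$. Thus $c$ is a Dirac class of weight one and mass $\pi([s]c) \neq 0$, which contradicts Proposition \ref{prop:Dirac}.
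\end{proof}

\section{Auxiliary lemmas}
\label{sec:lemmas}

\begin{notation}
\label{not:fibration}
Let $f : X \to Y$ be a fibration with $g_W(F)>0$. We use Notation \ref{not:slope} with $F'$ smooth. By Proposition \ref{prop:integral}, we may apply Proposition \ref{prop:divisor} to the form $\omega_0$ attached to $\lambda_0$. Let $D_0$ be the resulting divisor, and let $D \geq D_0$ be a Cartier divisor.

For $A \in \sA$ and a perfect flat $A$-algebra $B$, put
\begin{gather*}
E_m(B) = H^0(X_B, \sO(mD)), \qquad H_m(B) = H(X_B, \sO(-mD)), \\
N_{m,j}(B) = \Hom_{W(B)}\big(H_m(B)/V^{j+1}, \bT(B)\big).
\end{gather*}
The module $E_m(A)$ is finite and free, and $E_m(B) = E_m(A) \otimes_A B$. There are natural maps $N_{m,j}(B) \to N_{m',j'}(B)$ for $m' \geq m$ and $j' \geq j$.
\end{notation}

By Proposition \ref{prop:integral}, each $\lambda \in \Lambda$ maps $H_0(A)$ to $W(A)[1/p]$. Modulo any $p^rW(A)$ it factors through some $H_0(A)/V^j$. So by (W2) it extends to a $W(B)$-linear map $\lambda : H_0(B) \to W(B)[1/p]$, naturally in $B$. Inclusions of the form $\lambda(V^jH_0(B)) \subseteq W(B)$ hold for all $B$ if they hold for $B=\Omega$. For $\Omega$-algebras $B$, nothing depends on $A$.

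\begin{lemma}
\label{lem:retraction}
There are maps $\rho : N_{m,j}(B) \to E_{m+j+1}(B)$, not claimed to be additive, with the following properties.
\begin{enumerate}
\item The function $\rho(\xi)$ does not change when $m$ and $j$ are increased.
\item If $B \to B'$ is any homomorphism between perfect flat $A$-algebras, and $\xi' \in N_{m,j}(B')$ is compatible with $\xi \in N_{m,j}(B)$, then $\rho(\xi')$ is the image of $\rho(\xi)$.
\item We have $\rho([\beta]\xi) = \beta \rho(\xi)$ for $\beta \in B$.
\item If $h \in E_m(B)$ and $\xi(c) = \lambda_0([h]c)$, then $\rho(\xi) = h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi \in N_{m,j}(B)$. The map $\sigma^j \xi V^j : H_{mp^j}(B) \to \bT(B)$ is $W(B)$-linear and kills the image of $V$. So it is a $B$-linear form on $H^n(X_B, \sO(-mp^jD))$. By \eqref{eq:duality}, it is given by a section of $\omega_{X_B/B}(mp^jD)$. By Proposition \ref{prop:divisor}(2), this section equals $h\omega_0$ for a unique $h \in E_{mp^j+1}(B)$. In other words,
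\begin{equation}
\label{eq:leading}
\sigma^j \xi(V^j c) = \lambda_0([h]c) \quad \text{in } \bT(B), \qquad \text{for } c \in H_{m'}(B) \text{ and } m'>mp^j.
\end{equation}

If $j=0$, put $\rho(\xi) = h$. If $j>0$, define a $W(B)$-linear map $\xi_h : H_{m+1}(B) \to \bT(B)$ by
\[
\xi_h(c) = p^{-j} \sigma^{-j} \lambda_0\big([h]\, \varphi^j c\big) \bmod W(B).
\]
This makes sense because $(m+1)p^j \geq mp^j+1$. We have $\xi_h(V^jc) = \sigma^{-j}\lambda_0([h]c)$. So by \eqref{eq:leading}, the difference $\xi - \xi_h$ lies in $N_{m+1,j-1}(B)$. We define $\rho(\xi) = \rho(\xi-\xi_h)$ by induction on $j$.

The function $h$ does not change when $m$ is increased, and it becomes zero when $j$ is increased. This gives (1). The formation of $h$ and of $\xi_h$ commutes with $B \to B'$, which gives (2). Replacing $\xi$ by $[\beta]\xi$ replaces $h$ by $\beta^{p^j}h$, and $\xi_h$ by $[\beta]\xi_h$. This gives (3). In (4) we may take $j=0$, and then the claim is the definition of $\rho$.
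\end{proof}

The second lemma is independent of the geometry. Its equations resemble those for the quasi-fixed points of Borisov and Sapir \cite{BS}.

Let $E$ be a finite dimensional $\Omega$-vector space. We say that $\Theta : E^s \to E$ is \emph{homogeneous of degree $\theta$} if, for some power $q$ of $p$, the $q$-th powers of its coordinates are homogeneous polynomials of degree $\theta q$. This does not depend on the basis.

\begin{lemma}
\label{lem:fixed}
Suppose that a lattice $E(A) \subseteq E$ is given for each $A \in \sA$. Let $\Theta : E^s \to E$ be homogeneous of degree $\theta$, where $0<\theta<1$, and assume $\Theta(E(A)^s) \subseteq E(A)$ for all $A$. Let $E' \subseteq E$ be a subspace that is contained in the span of $\Theta(E'^s)$. Then $E'$ is contained in the span of $\bigcap_{A} E(A)$.
\end{lemma}

\begin{proof}
Replacing $E'$ by the span of $\Theta(E'^s)$ enlarges $E'$ and preserves the hypothesis. After finitely many such steps, $E'$ is equal to this span. Let $r = \dim E'$.

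For $g = (g_1,\dots,g_r)$ with $g_i \in E'^s$, put $\mathbf\Theta(g) = (\Theta(g_1), \dots, \Theta(g_r))$. We regard $g$ and $\mathbf\Theta(g)$ as columns of $sr$ and $r$ elements of $E'$. Consider the closed set
\[
I = \{ (g,C) \in E'^{sr} \times \Mat_{sr \times r}(\Omega) : g = C\, \mathbf\Theta(g) \}.
\]
Raise its equations to the $q$-th power. They then express the $q$-th power of each coordinate of $g$ as a polynomial of degree $\theta q<q$ in these coordinates, with coefficients that are polynomial in $C$. Hence $I$ is finite over $\Mat_{sr \times r}$.

Let $O \subseteq E'^{sr}$ be the set where $\mathbf\Theta(g)$ is a basis of $E'$ and the entries of $g$ span $E'$. Each of these two conditions defines a non-empty open set, so $O$ is dense and open. The part $I_O$ of $I$ over $O$ surjects onto $O$. Therefore
\[
\dim I_O \geq sr^2 = \dim \Mat_{sr \times r},
\]
and the image of $I_O$ contains a dense open subset of $\Mat_{sr \times r}$. Since $k$ is infinite, there is $(g,C) \in I_O$ such that $C$ has entries in $k$.

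For $A \in \sA$, let $\|\cdot\|$ be the norm on $E$ with unit ball $E(A)$, extended to tuples by taking the maximum. By homogeneity, $\|\mathbf\Theta(g)\| \leq \|g\|^\theta$. Since $k \subseteq A$, the equation $g = C\,\mathbf\Theta(g)$ gives $\|g\| \leq \|g\|^\theta$, and so $\|g\| \leq 1$. Thus the entries of $g$ lie in every $E(A)$, and they span $E'$.
\end{proof}

\section{Argument}
\label{sec:argument}

\begin{proof}[Proof of Theorem \ref{thm:functions}]
We use Notation \ref{not:fibration}. Let $x \in \sO(F \setminus D_F)$ be non-constant, say $x \in E_l(\Omega)$. Apply Proposition \ref{prop:relation} to the sections $s=x$ and $s'=1$ of $\sO_F(lD)$. We obtain an identity in $\bT(\Omega)$,
\begin{equation}
\label{eq:relation}
\lambda_0([x]c) = \sum_{\mu=1}^t \lambda_\mu\big(V^e[\beta_\mu x^{i_\mu}] \cdot c\big) \qquad \text{for all } c \in H_l(\Omega),
\end{equation}
where $0 \leq i_\mu \leq p^e-1$. We have taken the same $e \geq 1$ in all terms, which is possible because $V^{e+1}[h^p] = pV^e[h]$. After adding a zero term, we may assume that $\lambda_t = p^{-e}\lambda_0$, $i_t=0$ and $\beta_t=0$.

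Choose $j$ with $\lambda_\mu(V^{j+1}H(F)) \subseteq W(\Omega)$ for all $\mu$. Put $\theta = 1-p^{-e}$. Choose a multiple $m \geq l$ of $p^e$ so large that $\theta m+j+1 \leq m$. For $g = (g_\mu,g'_\mu)_\mu \in E_m(B)^{2t}$, define
\[
\xi_g(c) = \sum_{\mu=1}^t \lambda_\mu\Big( V^e\big[g_\mu^{\,i_\mu} (g'_\mu)^{p^e-1-i_\mu}\big] \cdot c \Big).
\]
The Witt vectors in this formula are sections of $W\sO(\theta mD)$, so $\xi_g \in N_{\theta m,j}(B)$. Lemma \ref{lem:retraction} now gives maps
\[
\Theta : E_m(B)^{2t} \to E_m(B), \qquad \Theta(g) = \rho(\xi_g),
\]
which are natural in $B$. We check the hypotheses of Lemma \ref{lem:fixed} for $E = E_m(\Omega)$, the lattices $E_m(A)$, and $E' = \Omega + \Omega x$.

\begin{itemize}
\item Take for $B$ the perfection of the coordinate ring of $E^{2t}$, and for $g$ the universal element. Naturality shows that the coordinates of $\Theta$ on $E^{2t}$ are $p$-power roots of polynomials. Since $\xi_{\beta g} = [\beta^\theta]\xi_g$, we have $\Theta(\beta g) = \beta^\theta \Theta(g)$. So $\Theta$ is homogeneous of degree $\theta$.
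\item Naturality for $A \to \Omega$ shows that $\Theta$ preserves the lattices.
\item Choose $g'_\mu \in \Omega$ with $(g'_\mu)^{p^e-1} = \beta_\mu$, and put $g_\mu = g'_\mu x$. Then $\Theta(g) = x$, by \eqref{eq:relation} and parts (1) and (4) of Lemma \ref{lem:retraction}. If instead $g'_t=1$ and all other entries vanish, then $\xi_g = \lambda_0$ and $\Theta(g)=1$.
\end{itemize}

By Lemma \ref{lem:fixed}, $x$ is an $\Omega$-linear combination of elements $h \in \bigcap_A E_m(A)$. It remains to show that each such $h$ is integral over $\sO(X \setminus D)$.

The function $h$ is defined over a finite extension $K'$ of $K$. Let $A_0$ be the local ring of a codimension one point of $Y$, and let $A'_0$ be its integral closure in $K'$. Then $h \in H^0(X_{A_0}, \sO(mD)) \otimes_{A_0} A'_0$. So the characteristic polynomial of $h$ for the extension $k(X) \subseteq k(X) \otimes_K K'$ has coefficients that are regular on $X_{A_0} \setminus D$. By Proposition \ref{prop:divisor}(1), every codimension one point of $X \setminus D$ lies in some $X_{A_0}$. As $X$ is normal, the coefficients lie in $\sO(X \setminus D)$.
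\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We may assume $\kappa(Y) \geq 0$. Take $r$ and $D_0$ from Theorem \ref{thm:functions}. After passing to multiples, $r\Delta$ is Cartier and there is a divisor $C \in |rK_Y|$. Put $D = D_0 + r\Delta$.

The transcendence degree of $\sO(F \setminus D_F)$ over $\Omega$ is $\kappa(K_F+\Delta_F)$. So by Theorem \ref{thm:functions}, the ring $\sO(X \setminus D)$ contains $\kappa(K_F+\Delta_F)$ functions that are algebraically independent over $K$. The ring $\sO(Y \setminus C) \subseteq K$ contains $\kappa(Y)$ functions that are algebraically independent over $k$. Taken together, these functions are algebraically independent over $k$. They are all regular on the complement of $D + f^*C \in |r(K_X+\Delta)|$, which proves the inequality.
\end{proof}

Theorem \ref{thm:main} follows by taking $\Delta=0$ and using Lemma \ref{lem:genus}.

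\begin{proof}[Proof of Theorem \ref{thm:effective}]
We first find a form to which Proposition \ref{prop:divisor} applies. If $H(F)_\bQ \neq 0$, use Proposition \ref{prop:integral} with $F'=F$.

If Frobenius is not nilpotent on $H^n(F,\sO_F)$, then the summand on which it is bijective is non-zero and has a basis of fixed vectors. So there is a non-zero linear form $\omega_0$ on $H^n(F,\sO_F)$ with $\omega_0(\varphi c) = \omega_0(c)^p$. For a model $\sF/A$, the image of $H^n(\sF,\sO_\sF)$ under $\omega_0$ is a finitely generated $A$-submodule of $\Omega$ that is closed under $p$-th powers. Hence it is contained in $A$.

In both cases we get a divisor $D_0 \in |rK_{X/Y}|$. This proves $\kappa(K_{X/Y}) \geq 0$ and $\kappa(K_X) \geq \kappa(Y)$.

If $Y$ is of general type, then after increasing $r$ some member of $|rK_Y|$ contains an effective ample divisor $C$. Since $Y \setminus C$ is affine, $\sO(X_K \setminus D_0)$ is a localization of $\sO(X \setminus (D_0+f^*C))$. The latter ring therefore has transcendence degree $\kappa(K_F) + \dim Y$ over $k$, which gives the last claim.
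\end{proof}

\section{An example}
\label{sec:example}

Over a base of general type, the Hasse--Witt condition suffices for all normal Gorenstein $X$, by \cite{Pat} or by Theorem \ref{thm:effective}. Here we show that it does not suffice over an elliptic curve.

Let $p \equiv 1 \pmod 6$ and $k \neq \overline{\bF}_p$. Let $Y$ be an elliptic curve with a non-torsion line bundle $N$ of degree zero. In $\bP_Y(N \oplus N^{-1} \oplus \sO_Y^2)$, let $X$ be the zero locus of
\[
h = (x_0x_1)^3 - x_2^6 - x_3^6 \in H^0(\sO(6)).
\]
Then $X \to Y$ is Zariski locally trivial. Its fiber $F$ is a sextic surface with two singular points. So $X$ is normal and Gorenstein, $\omega_X = \sO_X(2)$, and $\kappa(K_F)=2$.

The space $H^2(F,\sO_F)$ has as a basis the monomials $x^{-u}$ with all $u_i>0$ and $\sum u_i=6$. Frobenius sends $x^{-u}$ to $h^{p-1}x^{-pu}$, where monomials outside the basis are discarded. For $u=(2,2,1,1)$, the only basis monomial that occurs is $x^{-u}$ itself. Its coefficient is
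\[
\pm \frac{(p-1)!}{\left(\frac{2(p-1)}{3}\right)! \left(\frac{p-1}{6}\right)!^2},
\]
which is non-zero in $k$. So the Hasse--Witt matrix is not nilpotent.

Since $N$ is not torsion, global sections of $\sO_X(m)$ involve $x_0$ and $x_1$ only through their product. The section ring of $\sO_X(1)$ is therefore $k[x_0x_1,x_2,x_3]/(h)$. Hence
\[
\kappa(K_X) = 1 < 2 = \kappa(K_F) + \kappa(Y).
\]
In particular, $g_W(F)=0$ by Theorem \ref{thm:general}.

\appendix

\section{Frobenius eigenvalues in families}
\label{app:specialization}

For a proper hypercovering $Z_\bullet \to Z$ of a projective scheme over a perfect field, there is a spectral sequence \cite{Tsu}
\begin{equation}
\label{eq:descent}
E_1^{ij} = H^j_\rig(Z_i) \Rightarrow H^{i+j}_\rig(Z).
\end{equation}
By \cite{dJ}, the $Z_i$ can be taken smooth and projective. Over a finite field, $E_1^{ij}$ is then pure of weight $j$ \cite{KM}. In particular, $H^i_\rig(Z)$ has weights at most $i$.

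The following lemma is a consequence of standard results. We write $\Frob$ for the geometric Frobenius, and $\bV(M) = M^{\varphi^b=p^a}$ as above.

\begin{lemma}
\label{lem:specialization}
Let $U$ be a smooth connected $\bF_{p^b}$-variety with function field $K_1$, and let $Z \to U$ be projective. Let $\Omega \supseteq K_1$ be algebraically closed. After shrinking $U$, the following hold.
\begin{enumerate}
\item Each constituent of the representation $\bV(H^n_\rig(Z_\Omega))$ of $\Aut(\Omega/K_1)$ comes from a representation of $\pi_1(U)$.
\item Let $t \in U$ be a closed point with residue field $\bF_{p^{br}}$. The eigenvalues of $p^{ar}\Frob_t$ on the sum of these constituents are, with multiplicity, the Frobenius eigenvalues of slope $a/b$ on $H^n_\rig(Z_t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A finite purely inseparable extension of $K_1$ changes neither the groups involved nor the closed points and their residue fields. So we can construct a hypercovering over the perfect closure of $K_1$ and spread it out. We may thus assume that $Z$ has a proper hypercovering whose terms $Z_i$ are smooth and projective over $U$ for $i \leq n+2$.

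The relative crystalline cohomology of these terms consists of convergent $F$-isocrystals on $U$, compatibly with base change \cite{Ogu}. Hence, for $i+j \leq n+1$, the terms $E_2^{ij}$ of \eqref{eq:descent} at $\Omega$ and at the closed points are the fibers of convergent $F$-isocrystals $\mathcal E^{ij}$. Shrink $U$ so that these have constant Newton polygons.

Each $\mathcal E^{ij}$ then has a slope filtration \cite{Kat1}. Its graded piece of slope $a/b$, equipped with $p^{-a}\varphi^b$, is a unit-root isocrystal. This piece corresponds to a representation of $\pi_1(U)$, whose fiber at a geometric point is obtained by applying $\bV$ \cite{Cre}. At $t$, the operator $\varphi^{br}$ is the linear Frobenius tensored with $\sigma^{br}$, so the linear Frobenius acts on this fiber as $p^{ar}\Frob_t$. This proves (1) and (2) for the terms $E_2^{ij}$.

The higher differentials join terms with different values of $j$, and hence of different weights. So those entering or leaving total degree $n$ vanish at closed points. For the same reason, the corresponding representations of $\pi_1(U)$ have no common constituent. These differentials therefore also vanish over $\Omega$ after the exact functor $\bV$ is applied. The lemma follows.
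\end{proof}

\section{Frobenius eigenvalues of Kummer twists}
\label{app:Kummer}

We use the following theorems of Deligne. Let $Z$ be separated of finite type and of dimension $d$ over $\bF_q$.
\begin{itemize}
\item For a morphism $u$ from $Z$, the sheaf $R^ju_!\overline\bQ_\ell$ is mixed of weights at most $j$ \cite[3.3.1]{Del}.
\item If a lisse sheaf on a curve is pure of weight $w$, then its inertia invariants at a missing point have weights at most $w$ \cite[1.8.1]{Del}.
\item If all Frobenius eigenvalues of a sheaf on $Z$ are algebraic integers, then so are those on its $H^j_c$, and for $j>d$ they are divisible by $q^{j-d}$ \cite[Expos\'e XXI, \S 5]{SGA7}.
\end{itemize}
The local computation in the next proof is of the kind used by Katz for middle convolution \cite{Kat2}.

\begin{lemma}
\label{lem:Kummer}
Let $u : Z^\circ \to \bA^1$ be a morphism of separated schemes of finite type over $\bF_q$, with fibers of dimension less than $n$. Assume that the inertia group at $0$ acts unipotently on the generic stalk of each $\sK^j = R^ju_!\overline\bQ_\ell$. Let $N>1$ divide $q-1$. Let $\Sigma$ be a finite set of algebraic integers of weight $n$, none of them divisible by $q$.

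Then every dense open subset of $\bA^1 \setminus 0$ contains a closed point $z$ with the following property. For all $\alpha \in \Sigma$ and all non-trivial characters $\chi$ of $\mu_N$, the number $\alpha^{\deg z}$ is not an eigenvalue of $\Frob_z$ on $H^*_c\big(Z^\circ_{\overline\bF_q}, \sL_\chi(1-u/z)\big)$.
\end{lemma}

\begin{proof}
Let $\Sigma'$ be the set of Frobenius eigenvalues on the stalks of the $\sK^j$ at $0$ and on their generic stalks. The latter are regarded as representations of the decomposition group at $0$.

\smallskip
\emph{Step 1: each $\beta \in \Sigma'$ has weight less than $n$ or is divisible by $q$.} For the stalks at $0$, this follows from the weight bound if $j<n$, and from divisibility if $j \geq n$.

The inertia invariants of the generic stalk of $\sK^j$ have weights at most $j$. They embed in $H^1_c$ of $\sK^j$ on a small punctured Zariski neighborhood of $0$. So their eigenvalues are algebraic integers. For $j \geq n$ they are divisible by $q$, as one sees by applying the same argument to $\sK^j(1)$. Finally, the logarithm of the unipotent monodromy shows that every eigenvalue on the generic stalk has the form $q^i\beta_0$, with $i \geq 0$ and $\beta_0$ an eigenvalue on the invariants. This proves the claim.

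It follows that $\beta/\alpha$ is not a root of unity for any $\beta \in \Sigma'$ and $\alpha \in \Sigma$.

\smallskip
\emph{Step 2: the monodromy at $z=0$.} Extend $\sK^j \otimes \sL_\chi(z-u)$ by zero to $\bP^1_u \times \bA^1_z$, and let $\mathrm{pr}$ be the projection to $\bA^1_z$. Put
\[
\sH = \bigoplus_{i,j,\ \chi \neq 1} \sL_\chi(z)^{-1} \otimes R^i\mathrm{pr}_*\big(\sK^j \otimes \sL_\chi(z-u)\big).
\]
By the Leray spectral sequence, the eigenvalues in the statement are among those of $\Frob_z$ on $\sH$.

Consider the vanishing cycles for $\mathrm{pr}$ along $z=0$. Near a point with $u \neq 0$, including $u=\infty$, we have
\[
\sL_\chi(z-u) = \sL_\chi(-u) \otimes \sL_\chi(1-z/u),
\]
and the last factor is lisse. So there our sheaf is a lisse twist of a pullback from $\bP^1_u$, and it has no vanishing cycles.

At $u=0$, the vanishing cycles depend only on the restriction of $\sK^j$ to the henselization at $0$. They turn short exact sequences of such restrictions into triangles. By unipotence, this restriction is built, by extensions and kernels, from geometrically constant sheaves of rank one and skyscraper sheaves of rank one, all with eigenvalue in $\Sigma'$. A geometrically constant sheaf contributes no vanishing cycles, as the coordinate change $u \mapsto z-u$ shows. A skyscraper sheaf with eigenvalue $\beta$ contributes $\sL_\chi(z) \otimes \beta^{\deg}$.

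Now use the long exact sequence of vanishing cycles. It shows that each constituent of the generic stalk of $\sH$, as a representation of the decomposition group at $z=0$, is a character of one of two kinds:
\begin{enumerate}
\item[(i)] $\beta^{\deg}$ with $\beta \in \Sigma'$;
\item[(ii)] an unramified twist of $\sL_\chi(z)^{-1}$ with $\chi \neq 1$.
\end{enumerate}

\smallskip
\emph{Step 3: conclusion.} Suppose the lemma fails on a dense open set $U$. Shrink $U$ so that $\sH$ is lisse on it. The elements of $\Sigma$ are $\ell$-adic units, so
\[
\gamma \mapsto \prod_{\alpha \in \Sigma} \det\big(\gamma - \alpha^{\deg \gamma} \mid \sH\big)
\]
is a continuous class function on $\pi_1(U)$. It vanishes on all Frobenius elements. By Chebotarev's theorem, it vanishes identically.

In the decomposition group at $0$, choose a Frobenius lift $\gamma_1$, and an inertia element $\gamma_0$ that maps to a generator of $\mu_N$. Consider the finitely many numbers $\psi(\gamma_1)/\alpha$, where $\psi$ is a constituent and $\alpha \in \Sigma$. Choose $r>0$ divisible by the order of each of them that is a root of unity. Put $\gamma = \gamma_0\gamma_1^r$.

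If $\psi$ is of the first kind, then $\psi(\gamma)/\alpha^r = (\beta/\alpha)^r \neq 1$ by Step 1. If $\psi$ is of the second kind, then $\psi(\gamma)/\alpha^r$ either is not a root of unity or equals $\psi(\gamma_0) \neq 1$. So the class function does not vanish at $\gamma$, a contradiction.
\end{proof}

\end{document}
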